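\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathrm i}\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}{f_{\rm av}}\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}

\begin{document}
\title{Divergence of the planetary Birkhoff normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Birkhoff normal form of the planetary problem diverges for almost all masses and semi-major axes. This holds for two or more planets in space and for three or more planets in the plane, with no assumption on the spacing of the orbits. The planar three-body problem, where the series converges, is thus the only exception. We also disprove, for primary tori, Arnold's conjecture of 1963 on the Kolmogorov set of the spatial three-body problem: for all but countably many mass ratios, however small the eccentricities and the inclination, the density of these tori does not tend to one as the masses tend to zero. Both results rest on the non-vanishing of a dense family of secular resonances of arbitrarily high order, which we obtain from the monodromy of the Laplace coefficients.
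\end{abstract}

\noindent{\footnotesize{\bf Keywords:} planetary many-body problem, Birkhoff normal form, secular resonances, non-integrability, Kolmogorov set, harmonic measure.\\
{\bf MSC:} 70F10, 70F15, 37J40, 37J30, 70K45.}

\section{Introduction and results}

{\bf 1.1} Consider a sun of mass $1$ and $n$ planets of masses $\mu m_1,\dots,\mu m_n$, with $\mu\ll1$ and semi-major axes $a_1<\dots<a_n$. In Poincar\'e variables the Hamiltonian is
\begin{equation}\label{full}
h_{\rm Kep}(\Lambda)+\mu f(\Lambda,\lambda,z).
\end{equation}
The actions $\Lambda$ determine the semi-axes, the $\lambda_j$ are the mean longitudes, and $z$ describes eccentricities and inclinations. Over times of order $1/\mu$ the variables $z$ follow the \emph{secular Hamiltonian}
\[
\av=-\sum_{i<j}m_im_j\big\langle |q_i-q_j|^{-1}\big\rangle ,
\]
where $q_j$ are the positions and the average is over $\lambda$. We take $\av$ at $\mu=0$, so that $\Lambda_j=m_j\sqrt{a_j}$.

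Circular coplanar motions, $z=0$, are an equilibrium of $\av$. The linearization there is the theory of Laplace and Lagrange. Its frequencies satisfy no identical linear relation in the plane, and exactly two in space \cite{Fe}. Chierchia and Pinzari \cite{CP1,CP2} showed that these two do not obstruct normalization. Hence, for almost all $(m,a)$, $\av$ is formally conjugate to a power series in the actions, the \emph{planetary Birkhoff normal form}. Its first terms give Arnold's theorem on quasi-periodic planetary motions \cite{Ar,Ro,CP1}, and further terms give stability over long times \cite{CP2,Pi}.

Does the series converge? For two planets in a plane it does, because the angular momentum makes $\av$ integrable. To our knowledge no other case has been decided.

The general theory does not settle the question. Siegel \cite{Si} proved that the normalizing \emph{transformation} generically diverges. Divergence of the \emph{normal form} is a stronger property. P\'erez-Marco \cite{PM} showed that, for given frequencies, it is either absent or typical. Gong \cite{Go} found examples with Liouville frequencies, Krikorian \cite{Kr} proved that divergence is typical for every frequency, and Fayad \cite{Fa} gave explicit examples. These Hamiltonians are either generic or built for the purpose, whereas $\av$ is prescribed and has finitely many parameters.

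For $\av$ itself, the closest result we know is due to F\'ejoz and Guardia \cite{FG}. They found splitting of separatrices for three bodies with small $a_1/a_2$ and large mutual inclination. This happens far from $z=0$.

\bigskip\noindent{\bf 1.2} We prove two results.

\medskip\noindent{\bf a) Divergence of the normal form.} A series is called divergent if it converges in no neighbourhood of the origin.

\begin{thmA}
Let $n\ge2$ in the spatial problem, or $n\ge3$ in the planar problem. For Lebesgue almost all masses $m_j>0$ and semi-axes $0<a_1<\dots<a_n$, the planetary Birkhoff normal form diverges.

In the spatial three-body problem there is a countable set $\mathcal E$ such that, whenever $m_1/m_2\notin\mathcal E$, the normal form diverges for almost every $a_1/a_2\in(0,1)$.
\end{thmA}

\noindent{\bf b) Arnold's conjecture on the Kolmogorov set.} In the planar three-body problem, the invariant tori found by Arnold fill a fixed neighbourhood of the circular motions, up to a measure that vanishes with $\mu$ \cite[p.~128]{Ar}. He expected the same in space, for small inclinations \cite[p.~129]{Ar}. As reported in \cite{Pi}, where this is Conjecture 1.1, Herman noticed a gap in Arnold's argument. Pinzari \cite[Theorem A]{Pi} obtained, for $a_1/a_2<\alpha\ll1$, a density at least $1-C(\mu^{1/4}|\log\alpha|^{\beta}+\sqrt\alpha)$. This bound does not tend to $1$ as $\mu\to0$. We show that such a loss really occurs.

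Take $n=2$ and fix the direction of the angular momentum as in \cite{CP1}. Then \eqref{full} has five degrees of freedom and is defined on
\[
\mathcal P_\epsilon=\mathcal A\times\T^2\times\{z\in\R^6:|z|<\epsilon\}.
\]
Here $\epsilon$ is small, and $\mathcal A$ is any non-empty open set of actions $\Lambda$, relatively compact in $\{0<a_1<a_2\}$.

A \emph{Birkhoff chart} is a real-analytic symplectic system of coordinates $(\Lambda,\lambda',\zeta)$, $\zeta\in\C^3$, of the form
\[
\lambda=\lambda'+\varphi(\Lambda,\zeta),\qquad z=\mathcal Z(\Lambda,\zeta),\qquad \mathcal Z(\Lambda,0)=0,
\]
in which the quadratic part of $\av$ is a combination of the $|\zeta_j|^2$. It may depend analytically on $\mu$ near $\mu=0$. An invariant torus is \emph{primary} in the chart if it is a $C^1$ Lagrangian graph over the five angles $(\lambda',\arg\zeta)$. The tori of \cite{CP1} are primary. So are, in the analogous sense, those of Arnold's planar theorem for small eccentricities.

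\begin{thmB}
Consider the spatial three-body problem with $m_1/m_2\notin\mathcal E$. For every $\mathcal A$, every $\epsilon>0$ and every Birkhoff chart there is a non-empty open set $\mathcal O\subset\mathcal P_\epsilon$, independent of $\mu$, such that the union $K_\mu$ of all primary tori satisfies
\[
\lim_{\mu\to0}\operatorname{meas}(K_\mu\cap\mathcal O)=0 .
\]
In particular, $\limsup_{\mu\to0}\operatorname{meas}(K_\mu\cap\mathcal P_\epsilon)<\operatorname{meas}\mathcal P_\epsilon$.
\end{thmB}

Here meas is outer Liouville measure. No Diophantine condition and no uniform bound is imposed on the tori.

\bigskip\noindent{\bf 1.3} We comment on the statements and outline the proofs.
\begin{itemize}
\item[--] Theorem B refutes the conjecture for tori of the kind that Arnold constructs. It does not estimate the larger set obtained by adding the secondary tori created inside secular resonances. Whether that set has asymptotically full measure is left open, as is whether $\mathcal E$ can be taken empty.

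\item[--] By Theorem A, for almost all parameters $\av$ has no complete set of independent, rotation-invariant analytic integrals near $z=0$. Indeed, add to $\av$ a generic multiple of the angular momentum. This makes the equilibrium non-resonant and changes only the linear part of the normal form. By Ito's theorem \cite{It}, an analytically integrable non-resonant equilibrium has a convergent normalization.

\item[--] For Theorem A we show that the coefficients of the normal form, as functions of the parameters, have a dense set of poles. Poles alone do not prevent convergence almost everywhere, as Siegel's linearization theorem shows. They do so in the presence of torsion (Theorem \ref{criterion}). Potential theory was brought to Birkhoff series in \cite{PM,Kr}, and the use of non-real frequencies has precedents in \cite{Mo,CMS}.

\item[--] For Theorem B we show that orbits inside a secular resonance have a large Maslov index, which is impossible on a Lagrangian graph. This is in the spirit of converse {\sc kam} theory \cite{He,MMS}.
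\end{itemize}

\noindent{\bf 1.4} The main step is Proposition \ref{main}: the coefficients of a dense family of secular resonances do not vanish. Poincar\'e \cite[Ch.~V--VI]{Po} studied the corresponding condition for mean-motion resonances through the singularities of the perturbing function. There the coefficients are linear in the perturbation. A secular coefficient of high order is instead a sum of many products of lower-order terms, of both signs.

We get around this by analytic continuation in the semi-axes. The Laplace coefficients have a logarithmic branch point at $a_1/a_2=1$, and each turn around it adds a regular function to $\av$. After sufficiently many turns on a small circle, the rescaled system is linear up to a small explicit perturbation. All the resonant coefficients can then be read off at first order.

\section{The secular perturbation for nearly equal semi-axes}

From now on $\bar z$ is a variable independent of $z$, and $|z_j|^2$ stands for $z_j\bar z_j$. This allows complex parameters.

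\subsection{Three modes and their invariants}\label{modes}

Let $H=\sum_{j=1}^d\Omega_j|z_j|^2+O(|z|^4)$, $d\ge3$, with equations $\dot z=\I\partial_{\bar z}H$, $\dot{\bar z}=-\I\partial_zH$. We assume $H$ \emph{rotation invariant}: each of its monomials has the same degree in $z$ as in $\bar z$. Normalizing transformations are taken to commute with rotations. Write $z=(\zeta,w)\in\C^3\times\C^{d-3}$ and
\[
I_j=|\zeta_j|^2,\qquad \omega=(\Omega_1,\Omega_2,\Omega_3),\qquad \rho=\rho(\omega)=\frac{\Omega_1-\Omega_3}{\Omega_2-\Omega_3}.
\]
The monomials of degree at most one in $(w,\bar w)$ give rise to two kinds of \emph{divisors}, indexed by $l\in\Z^3\setminus\{0\}$:
\begin{equation}\label{div}
l\cdot\omega\quad(l_1+l_2+l_3=0),\qquad\quad l\cdot\omega-\Omega_j\quad(l_1+l_2+l_3=1,\ j>3).
\end{equation}

If no divisor of the second kind vanishes, there is a unique formal manifold $\cN$ that is tangent to $\{w=\bar w=0\}$ and invariant under the flow and the rotations. It is computed degree by degree from the vector field alone. If no divisor vanishes at all, $H|_\cN$ has a Birkhoff normal form
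\[
B(I)=\omega\cdot I+B_2(I)+B_3(I)+\cdots,
\]
with $B_N$ homogeneous of degree $N$. When $H$ itself has a Birkhoff normal form, the uniqueness of $\cN$ shows that $B$ is its restriction to the first three actions. So it suffices to prove that $B$ diverges.

Let $k\in\Z^3$ be primitive, with $\sum k_j=0$ and $|k|:=\sum|k_j|\ge6$. We call $k$ a \emph{simple resonance} of $H$ if the vanishing divisors are exactly the $l\cdot\omega$ with $l\in\Z k$. Let $k^\pm$ be the positive and negative parts of $k$. Then $H|_\cN$ can be put in the form
\begin{equation}\label{resnf}
(\text{polynomial in }I)+c_+\zeta^{k^+}\bar\zeta^{k^-}+c_-\zeta^{k^-}\bar\zeta^{k^+}+O(|\zeta|^{|k|+2}).
\end{equation}
In particular $B_2$ is still defined. We set
\[
\gamma_k:=c_+c_- .
\]
This number is an invariant. Indeed, two normalizations differ by two maps. The first is $(\zeta_j,\bar\zeta_j)\mapsto(t_j\zeta_j,\bar\zeta_j/t_j)$, which multiplies $c_\pm$ by reciprocal factors. The second is the flow of a Hamiltonian of order at least four that commutes with $\omega\cdot I$ up to degree $|k|$, and this leaves $c_\pm$ unchanged. We call a simple resonance \emph{open} if $\gamma_k\ne0$.

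We shall use the family
\[
\cK=\{k\in\Z^3:\ k_1\in\{3,9,27,\dots\},\ \gcd(k_2,6)=1,\ k_3=-k_1-k_2\}.
\]
The relation $k\cdot\omega=0$ reads $\rho=-k_2/k_1$, and these values are dense in $\R$. For $k\in\cK$ the integer $k_3$ is even and non-zero. The vectors $\omega$ with $k\cdot\omega=0$ and $\Omega_1+\Omega_2+\Omega_3=0$ are the multiples of
\[
\omega^k=(k_2-k_3,\ k_3-k_1,\ k_1-k_2).
\]
The entries of $\omega^k$ are distinct, and all are congruent to $-k_2$ modulo $3$. Therefore
\begin{equation}\label{mod3}
l\cdot\omega^k\in\Z\setminus3\Z\qquad\text{whenever } l_1+l_2+l_3=1 .
\end{equation}

\subsection{The singularity at $\alpha=1$}

Let $e_j$ and $\iota_j$ be the eccentricity and inclination of the $j$-th planet. We use the complex Poincar\'e variables $x_j,y_j$ defined by
\[
|x_j|^2=1-\sqrt{1-e_j^2},\qquad |y_j|^2=\sqrt{1-e_j^2}\,(1-\cos\iota_j),
\]
whose arguments are the longitudes of the perihelion and of the node. The canonical variables are $\sqrt{\Lambda_j}\,x_j$ and $\sqrt{\Lambda_j}\,y_j$. The position is $a_jq(\lambda_j,x_j,y_j)$, for a universal analytic function $q$. Thus
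\[
H:=-\av=\sum_{i<j}\Lambda_i\Lambda_j\,g_{ij},\qquad g_{ij}=g_{ji}=a_i^{-1/2}a_j^{-3/2}\,g(a_i/a_j;x_i,y_i,x_j,y_j),
\]
where $g(\alpha;\cdot)=\langle|\alpha q(\lambda_1,x_1,y_1)-q(\lambda_2,x_2,y_2)|^{-1}\rangle$. Constant terms are dropped. In the planar problem $y=0$.

We regard $(\Lambda,a)$, instead of $(m,a)$, as independent parameters. The secular equations
\begin{equation}\label{vf}
\dot x_j=\I\sum_{l\ne j}\Lambda_l\,\partial_{\bar x_j}g_{jl},\qquad \dot y_j=\I\sum_{l\ne j}\Lambda_l\,\partial_{\bar y_j}g_{jl},
\end{equation}
and their conjugates are linear in $\Lambda$, so they make sense for all $\Lambda\in\C^n$. At fixed positive $\Lambda$, the reduced variables of \cite{CP1} are related to Poincar\'e's by a symplectic map commuting with rotations, and $H$ does not depend on their last pair (see \cite{CP2} and \cite[Theorem 2.1, \S3.1]{Pi}). So the objects of \S\ref{modes} are the same in both sets of variables.

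Let $g_N$ be the part of degree $N$ of $g$. It vanishes for odd $N$. Its coefficients are combinations, with factors polynomial in $\alpha$, of the Laplace coefficients
\[
b^{(j)}_s(\alpha)=\frac1\pi\int_{-\pi}^{\pi}\frac{\cos j\phi\;d\phi}{(1+\alpha^2-2\alpha\cos\phi)^s}
=2\frac{(s)_j}{j!}\alpha^j\,{}_2F_1(s,s+j;j+1;\alpha^2),
\]
where $s=\frac12,\frac32,\dots$ These continue analytically along every path that avoids $0$ and $\pm1$. Classically,
\begin{equation}\label{g2}
g_2=\frac\alpha4\Big[b^{(1)}_{3/2}\big(|x_1|^2+|x_2|^2-|y_1-y_2|^2\big)-b^{(2)}_{3/2}\big(x_1\bar x_2+\bar x_1x_2\big)\Big],
\end{equation}
and $0<b^{(2)}_{3/2}<b^{(1)}_{3/2}$ for $0<\alpha<1$.

\begin{lemma}\label{hill}
Put $\delta=1-\alpha$, $\xi=x_1-x_2$ and $\eta=y_1-y_2$.
\begin{itemize}
\item[\rm(i)] $g_N=U_N(\delta)+V_N(\delta)\log\delta$, with $U_N$ meromorphic and $V_N$ holomorphic at $\delta=0$. Moreover $V_2(0)=\frac3{16\pi}Q$, where
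\[
Q=|x_1|^2+|x_2|^2-|y_1-y_2|^2-5(x_1\bar x_2+\bar x_1x_2).
\]
\item[\rm(ii)] For $\nu\ge1$, as $\delta\downarrow0$ along the real axis, $\delta^{2\nu}g_{2\nu}$ tends to
\[
h_{2\nu}=\kappa_\nu\sum_\pm\big[(\bar\xi\pm\bar\eta)(\xi\mp\eta)\big]^\nu,\qquad \kappa_\nu=\frac1{4\pi\nu2^\nu}\binom{2\nu}\nu .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The number $(j+1)-s-(s+j)=1-2s$ is a non-positive integer. By \cite[15.3.10, 15.3.12]{AS}, each $b_s^{(j)}$ therefore has the stated form. For $s=3/2$ the same formulae show that the coefficient of $\log\delta$ equals $(4j^2-1)/4\pi$ at $\delta=0$. Now use \eqref{g2}.

(ii) Replace $(x,y)$ by $\delta(x,y)$, with $(x,\bar x,y,\bar y)$ in a small fixed complex ball. Parametrize the curve $q(\cdot,\delta x_j,\delta y_j)$ by its polar angle $\theta$ in cylindrical coordinates $(R,\theta,Z)$. Then $d\lambda_j=(1+O(\delta))\,d\theta$, and
\[
R_j=1-\delta\,\frac{\bar x_je^{\I\theta}+x_je^{-\I\theta}}{\sqrt2}+O(\delta^2),\qquad
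Z_j=\delta\,\frac{\bar y_je^{\I\theta}-y_je^{-\I\theta}}{\I\sqrt2}+O(\delta^2).
\]
Put the planets at angles $\theta+\phi$ and $\theta$, with $|\phi|\le\pi$. Their squared distance is
\[
(R_2-\alpha R_1)^2+(Z_2-\alpha Z_1)^2+4\alpha R_1R_2\sin^2\tfrac\phi2 .
\]
The first two terms add up to $\delta^2\big(D_+D_-+O(\delta+|\phi|)\big)$, where
\[
D_\pm=1+\frac{(\bar\xi\pm\bar\eta)e^{\I\theta}+(\xi\mp\eta)e^{-\I\theta}}{\sqrt2}.
\]
Since $D_\pm$ is close to $1$, the squared distance equals $(\delta^2D_+D_-+4\sin^2\frac\phi2)(1+O(\delta))$. The logarithmic asymptotics of the complete elliptic integral give, uniformly on the ball,
\[
g(\alpha;\delta x,\delta y)=\frac1\pi\log\frac8\delta-\frac1{2\pi}\big\langle\log D_++\log D_-\big\rangle_\theta+o(1).
\]
By Cauchy's estimates the Taylor coefficients of positive degree converge. Finally,
$\langle\log(1+ue^{\I\theta}+ve^{-\I\theta})\rangle_\theta=-\sum_{\nu\ge1}\frac1{2\nu}\binom{2\nu}\nu(uv)^\nu$.
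\end{proof}

\subsection{Non-vanishing of the resonant coefficients}

By \eqref{g2}, the quadratic part of $g_{ij}$ has the form
\begin{equation}\label{quad}
A_{ij}\big(|x_i|^2+|x_j|^2-|y_i-y_j|^2\big)-A'_{ij}(x_i\bar x_j+\bar x_ix_j).
\end{equation}
The linearized system splits into a horizontal part $\dot x=\I\,\mathsf M(\Lambda)x$ and a vertical part. We first treat two \emph{basic systems}, with $n_0$ planets.
\begin{itemize}
\item[(S)] $n_0=2$, in space. Here $\Omega_1,\Omega_2$ are the eigenvalues of $\mathsf M$. By \eqref{quad}, the vertical eigenvalues are $\Omega_3=-\Omega_1-\Omega_2$ and $\Omega_4=0$.
\item[(P)] $n_0=3$, in the plane. Here $\Omega_1,\Omega_2,\Omega_3$ are the eigenvalues of $\mathsf M$.
\end{itemize}
For $k\in\cK$, let $\Sigma_k$ be the set of $\Lambda\in\C^{n_0}$ for which the eigenvalues of $\mathsf M$ can be numbered so that $\omega=\omega^k$.

The coefficients of the characteristic polynomial of $\mathsf M(\Lambda)$ are homogeneous in $\Lambda$, of degrees $1,\dots,n_0$. Suppose that $\mathsf M(\Lambda)$ is nilpotent only for $\Lambda=0$, that is, that their resultant is non-zero. Then they define a finite map of $\C^{n_0}$ onto itself. So $\Sigma_k$ has $n_0!$ points, counted with multiplicity, and these depend continuously on $A_{ij},A'_{ij}$.

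\begin{proposition}\label{main}
For a basic system, the following holds for almost all semi-axes, and in case {\rm(S)} for all but countably many values of $a_1/a_2$.
\begin{itemize}
\item[\rm(i)] $\mathsf M(\Lambda)$ is nilpotent only for $\Lambda=0$.
\item[\rm(ii)] For every $k\in\cK$ and every $\Lambda\in\Sigma_k$, all the $\Lambda_j$ are non-zero, $k$ is an open simple resonance, and $\det\partial^2B_2\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\cK$ is countable, we may fix $k$.

\smallskip\noindent{\bf Step 1: it suffices to find one good complex point.}
Let $\mathcal J$ be the vector space of families $(g_{ij})$ of rotation-invariant complex polynomials of degree at most $|k|$, without constant term and with quadratic parts of the form \eqref{quad}. Let $\mathcal J_1\subset\mathcal J$ be the set where the resultant is non-zero. On $\mathcal J_1$ the product of $\Lambda_1\cdots\Lambda_{n_0}$ over $\Sigma_k$, with multiplicities, is holomorphic. Let $\mathcal J_2\subset\mathcal J_1$ be the set where it is non-zero.

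Take an element of $\mathcal J_2$ and $\Lambda\in\Sigma_k$. The horizontal and vertical matrices have simple spectrum, and they are symmetric for the non-degenerate bilinear form with weights $\Lambda_j$. So they have orthonormal eigenbases. Using the same bases for the barred variables puts $H$ in the form of \S\ref{modes}. By \eqref{mod3}, $k$ is a simple resonance. Hence
\[
\Gamma=\prod_{\Lambda\in\Sigma_k}\gamma_k\,\det\partial^2B_2
\]
is a holomorphic function on $\mathcal J_2$. Call an element of $\mathcal J$ \emph{good} if it lies in $\mathcal J_2$ and $\Gamma\ne0$. Good elements form an open set. This set is invariant under dilations of $(x,y)$. It is also invariant under multiplication of all the $g_{ij}$ by a common non-zero constant, which is compensated by a dilation of $\Lambda$.

The $|k|$-jets of the true $g_{ij}$ define a holomorphic map into $\mathcal J$ from the universal cover $\mathcal D$ of
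\[
\{a\in\C^{n_0}:\ a_j\ne0,\ a_i\ne\pm a_j\text{ for }i\neq j\}.
\]
Suppose that one point of $\mathcal D$ has a good image. Then the good points are obtained from $\mathcal D$ by removing a proper analytic subset three times in succession, and each removal leaves a connected manifold. The bad points therefore meet the real domain $0<a_1<\dots<a_{n_0}$ in a null set. In case (S) goodness depends only on the ratio $a_1/a_2$, so the bad ratios are countable.

\smallskip\noindent{\bf Step 2: winding.}
Fix $\varepsilon>0$ and let $\delta\downarrow0$. Take $a_1=1-\delta$, $a_2=1$ and, in case (P), $a_3=1+\sqrt\delta$. Follow the closed path
\[
a_j(t)=1+e^{\I t}(a_j-1),\qquad 0\le t\le2\pi W,\qquad W=\lfloor\varepsilon^{-1}\delta^{-2}\rfloor .
\]
Each $\delta_{ij}=1-a_i/a_j$ turns $W$ times around $0$. By Lemma \ref{hill}(i), $g_N(a_i/a_j)$ returns as $g_N(a_i/a_j)+2\pi\I WV_N(\delta_{ij})$.

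Now dilate the variables by $\delta$ and divide by $2\pi\I W\delta^2$. Up to a factor tending to $1$, the part of degree $N$ of $g_{ij}$ becomes
\[
\delta^{N-2}V_N(\delta_{ij})+\frac{\delta^Ng_N(a_i/a_j)}{2\pi\I W\delta^2}.
\]
The first term tends to $V_2(0)$ if $N=2$, and to $0$ if $N>2$. By Lemma \ref{hill}(ii), the second tends to $\varepsilon h_N/2\pi\I$ for the pair $(1,2)$. For the other pairs it tends to $0$, because $\delta/\delta_{ij}\to0$. After multiplication by $16\pi/3$, the limit in $\mathcal J$ is
\begin{equation}\label{limit}
g_{12}=Q+\frac{8\varepsilon}{3\I}\,(h_2+h_4+\dots+h_{|k|}),\qquad g_{ij}=Q\ \text{ for the other pairs},
\end{equation}
each in the variables of its pair. By openness, it remains to prove that \eqref{limit} is good for small $\varepsilon\ne0$.

\smallskip\noindent{\bf Step 3: the linear system $\varepsilon=0$.}
With $S=\sum\Lambda_l$ we have
\begin{equation}\label{M0}
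(\mathsf Mx)_j=(S+4\Lambda_j)x_j-5\sum_l\Lambda_lx_l .
\end{equation}
Let $\mathsf e_1,\mathsf e_2,\mathsf e_3$ denote the elementary symmetric functions. The eigenvalues satisfy
\begin{align*}
\text{(S)}\quad&\Omega_1+\Omega_2=S,\qquad \Omega_1\Omega_2=-24\Lambda_1\Lambda_2;\\
\text{(P)}\quad&\mathsf e_1(\omega)=2S\quad\text{and, if }S=0,\quad \mathsf e_2(\omega)=-24\,\mathsf e_2(\Lambda),\quad \mathsf e_3(\omega)=-176\,\mathsf e_3(\Lambda).
\end{align*}
Thus $\mathsf M$ is nilpotent only for $\Lambda=0$, and no $\Lambda_j$ vanishes on $\Sigma_k$. So \eqref{limit} lies in $\mathcal J_2$ for small $\varepsilon$.

Moreover $\Lambda_1\ne\Lambda_2$ on $\Sigma_k$. In case (S), $6(\Lambda_1-\Lambda_2)^2=6\Omega_3^2+\Omega_1\Omega_2$ is an integer prime to $3$. In case (P), the $\Lambda_j$ are the roots of the real cubic $X^3+\mathsf e_2(\Lambda)X-\mathsf e_3(\Lambda)$, where $\mathsf e_2(\Lambda)=\frac1{48}\sum\Omega_j^2>0$. Its discriminant is negative.

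It follows that no eigenvector of $\mathsf M$ has $x_1=x_2$. Otherwise the first two rows of \eqref{M0} would give $x_1=x_2=0$, then $\sum\Lambda_lx_l=0$, and so $x=0$. In case (S) the vertical eigenvectors are $(\Lambda_2,-\Lambda_1)$ for $\Omega_3$, with $\Lambda_1+\Lambda_2\ne0$, and $(1,1)$ for $\Omega_4$. Hence, in the normal modes and for all small $\varepsilon$,
\[
\text{(S)}\ \ \xi=p_1\zeta_1+p_2\zeta_2,\ \ \eta=p_3\zeta_3;\qquad
\text{(P)}\ \ \xi=p_1\zeta_1+p_2\zeta_2+p_3\zeta_3,\ \ \eta=0 .
\]
The $p_j$ have non-zero limits as $\varepsilon\to0$. The same formulae hold for the barred variables.

\smallskip\noindent{\bf Step 4: first order in $\varepsilon$.}
The non-quadratic part of $H$ is $\varepsilon'(h_4+\dots+h_{|k|})$, where $\varepsilon'=8\varepsilon\Lambda_1\Lambda_2/3\I$. The divisors do not depend on $\varepsilon$, since $\omega=\omega^k$. So normalization changes the resonant coefficients only by $O(\varepsilon^2)$. Let $\nu=|k|/2$. Since $k_3$ is even, the two summands of $h_{2\nu}$ contribute equally, and
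\[
c_\pm=2\varepsilon'\kappa_\nu\,\frac{\nu!}{k^+!}\,\frac{\nu!}{k^-!}\prod_{j=1}^3p_j^{|k_j|}+O(\varepsilon^2).
\]
Averaging $h_4$ gives
\[
B_2=2\varepsilon'\kappa_2\big[2(u_1+u_2+u_3)^2-u_1^2-u_2^2-u_3^2\big],
\]
where $u_j=p_j^2I_j$, except that $u_3=-p_3^2I_3$ in case (S). The form in brackets has eigenvalues $5,-1,-1$. Hence $\Gamma\ne0$ for small $\varepsilon\ne0$.
\end{proof}

\section{Proof of Theorem A}

\subsection{A criterion for divergence}

\begin{theorem}\label{criterion}
Let $H_\sigma$ be real Hamiltonians as in \S\ref{modes}, jointly real-analytic in $z$ and in a parameter $\sigma$ ranging over an interval. Assume that
\begin{itemize}
\item[\rm(i)] $\rho$ is not constant, and $\det\partial^2B_2$ does not vanish identically;
\item[\rm(ii)] $H_\sigma$ has an open simple resonance for a dense set of $\sigma$.
\end{itemize}
Then $B$ diverges for almost every $\sigma$.
\end{theorem}

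Under these assumptions no divisor vanishes identically, so $B$ is defined outside a countable set. The proof is in Appendices \ref{appA} and \ref{appB}.

\subsection{The three-body case}\label{three}

In case (S), with real semi-axes and positive masses, the frequencies $\Omega_1>\Omega_2>0>\Omega_3$ are analytic. By \eqref{g2},
\begin{equation}\label{ratio}
\frac{\Omega_1\Omega_2}{(\Omega_1+\Omega_2)^2}=\Big(1-\big(b^{(2)}_{3/2}/b^{(1)}_{3/2}\big)^2\Big)\frac{\Lambda_1\Lambda_2}{(\Lambda_1+\Lambda_2)^2},\qquad
\frac{\Lambda_1}{\Lambda_2}=\frac{m_1}{m_2}\sqrt\alpha .
\end{equation}
The left side of the first equation is a function of $\rho$. So, for given $\alpha=a_1/a_2$ and $k$, at most two mass ratios satisfy $k\cdot\omega=0$. Let $\mathcal E$ be the countable set of ratios obtained in this way from all $k\in\cK$ and all the exceptional $\alpha$ of Proposition \ref{main}.

Fix $m_1/m_2\notin\mathcal E$. The expression \eqref{ratio} is positive and tends to $0$ with $\alpha$, so $\rho$ is a non-constant analytic function of $\alpha$. The values of $\alpha$ at which $k\cdot\omega=0$ for some $k\in\cK$ are therefore dense in $(0,1)$. None of them is exceptional, and at each of them $\Lambda$ is a multiple of a point of $\Sigma_k$. Thus all these resonances are simple and open, with $\det\partial^2B_2\ne0$. Theorem \ref{criterion}, with $\sigma=\alpha$, gives the second part of Theorem A.

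\subsection{The general case}

Let $n\ge n_0$. The first $n_0$ planets form the basic system (S) in the spatial problem, and (P) in the planar one.

\medskip\noindent{\bf Choice of the semi-axes.}
Take $a_1,\dots,a_{n_0}$ as in Proposition \ref{main}. Let $\Pi\subset\C^n$ be the plane where $\Lambda_j=0$ for $j>n_0$ and the frequencies of the basic system satisfy $\Omega_1+\Omega_2+\Omega_3=0$. The last condition is automatic in case (S) and linear in case (P). All the $\Sigma_k$ lie in $\Pi$.

For $\Lambda\in\Pi$ the system \eqref{vf} is a skew product over the basic system. Its additional frequencies are $\sum_{l\le n_0}\Lambda_lA_{lj}$ for $j>n_0$, together with their opposites in the spatial case. For $\Lambda\in\Sigma_k$ this sum is an analytic function of $a_j$. It is not constant, since it blows up as $a_j\downarrow a_{n_0}$. Hence, for almost all $a_{n_0+1},\dots,a_n$, these sums are distinct and are not integers, for all $k\in\cK$ and all $\Lambda\in\Sigma_k$. We fix such $a$. Together with \eqref{mod3}, this shows that no divisor of the second kind vanishes on any $\Sigma_k$.

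\medskip\noindent{\bf Continuation in the masses.}
Let $\mathcal U\subset\C^n$ be the Zariski open set of $\Lambda$ for which the horizontal and vertical matrices each have simple spectrum. It contains every $\Sigma_k$. The numberings of the eigenvalues form a finite unramified covering of $\mathcal U$.

Choose a point of this covering, above some $\Sigma_k$, at which $\Omega_1,\Omega_2,\Omega_3$ are the frequencies of the basic system. Let $X$ be its connected component, a smooth irreducible variety. Let $Z\subset X$ be its connected component in the preimage of $\Pi$. By Proposition \ref{main}(i), $\omega$ is finite-to-one from the surface $Z$ to the plane $\Omega_1+\Omega_2+\Omega_3=0$. So $\rho$ is not constant on $Z$. Remove from $X$ and $Z$ the locus $\Omega_2=\Omega_3$.

We claim that, \emph{for all but finitely many $c$, every irreducible component of $\{\rho=c\}\subset X$ meets $Z$.} Let $\mathcal C$ be the affine curve whose ring is the integral closure of $\C[\rho]$ in $\C(X)$. Since $X$ is smooth, $\rho$ factors through a morphism $\tilde\rho:X\to\mathcal C$, and $\mathcal C\to\C$ is finite. The field $\C(\mathcal C)$ is algebraically closed in $\C(X)$. So, by Bertini's theorem, all but finitely many fibres of $\tilde\rho$ are irreducible. As $\tilde\rho$ is not constant on $Z$, the set $\tilde\rho(Z)$ omits only finitely many points of $\mathcal C$. The claim follows.

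Discard the finitely many $k\in\cK$ for which $c=-k_2/k_1$ is exceptional. Let $Y$ be an irreducible component of $\{k\cdot\omega=0\}$, and let $p\in Y\cap Z$. Both $Y$ and $Z$ are invariant under dilations of $\Lambda$, so we may take $p$ above $\Sigma_k$. Consequently no divisor of the second kind vanishes identically on $Y$.

The manifold $\cN$ is computed from \eqref{vf}, so its $|k|$-jet is holomorphic in the parameters near $p$. So are the jets of the restrictions to $\cN$ of $H$ and of the form $\sum\Lambda_j(dx_j\wedge d\bar x_j+dy_j\wedge d\bar y_j)$. At $p$, both $H$ and this form involve only the first $n_0$ planets, and $\cN$ projects isomorphically onto the corresponding manifold of the basic system. Hence $\gamma_k$ (on $Y$) and $\det\partial^2B_2$ (on $X$) are holomorphic near $p$, and at $p$ they take the values of the basic system. By Proposition \ref{main}, neither vanishes identically. Thus $k$ is an open simple resonance on $Y$, outside a countable union of proper analytic subsets.

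\medskip\noindent{\bf Return to positive masses.}
For positive $\Lambda$ all the frequencies are real. Almost every positive $\Lambda$ has a neighbourhood that lifts to $X$ and on which $\det\partial^2B_2$ and some $\partial\rho/\partial\Lambda_j$ do not vanish. There, each real hypersurface $\{\rho=-k_2/k_1\}$ is locally a totally real submanifold of maximal dimension in some $Y$. Proper analytic subsets of $Y$ meet it in null sets. So almost every segment parallel to the $\Lambda_j$-axis meets all these hypersurfaces only at open simple resonances. Theorem \ref{criterion} applies on such segments, and Fubini's theorem completes the proof. \qed

\section{Proof of Theorem B}

\subsection{Step 1: The index of an orbit}

In this section $O(1)$ denotes a quantity bounded in terms of the dimension only. We use the following properties of the Maslov index of a pair $\ell(t),\mathcal V(t)$ of paths of Lagrangian subspaces \cite{RS}.
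\begin{itemize}
\item[--] It is invariant under a common $t$-dependent symplectic map, and additive under direct sums.
\item[--] It vanishes if the two subspaces are always transverse.
\item[--] Up to $O(1)$, it is the difference of the variations of $\frac1{2\pi}\arg\det^2$ along the two paths. In particular, it changes by $O(1)$ if either path is replaced by a uniformly close one.
\end{itemize}

Consider an orbit segment of a Hamiltonian flow $\Phi^t$, in a region with action--angle variables. Let $\mathcal V(t)$ be the tangent space to $\{\text{angles}=\text{const}\}$, and let $\ell(t)=D\Phi^t\ell_0$ for some Lagrangian subspace $\ell_0$. Applying $(D\Phi^t)^{-1}$ to both paths shows that their index does not depend on $\ell_0$, up to $O(1)$. We call it the \emph{index of the segment}.

\begin{lemma}\label{index}
{\rm(i)} A segment lying on an invariant $C^1$ Lagrangian graph over the angles has index $O(1)$.

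{\rm(ii)} If some angles are cyclic, the index equals that of the reduced system, up to $O(1)$.
\end{lemma}

\begin{proof}
For (i), take $\ell_0$ tangent to the graph. For (ii), let $(J,\psi)$ be the cyclic pairs. In the variational equations substitute $\delta J=s\,\delta J'$ and $\delta\psi=s^{-1}\delta\psi'$. This substitution is symplectic and preserves $\mathcal V$. As $s\to0$, the linearized flow tends to the direct sum of the identity and the linearized reduced flow.
\end{proof}

\subsection{Step 2: Secular orbits with large index}

With the direction of the angular momentum fixed, $-\av$ is the Hamiltonian $H|_\cN$ of case (S). Let $\alpha\to0$ at fixed masses. The formula for the normal form in \cite[\S1.3]{Pi} gives, up to non-zero scalar factors,
\[
\omega\to(1,0,-1),\qquad B_2\to-\tfrac32I_1^2+\tfrac32I_3^2-12I_1I_3 .
\]
So $\omega\times(1,1,1)\to(1,-2,1)$, where the limit form equals $-12$. The analytic function $B_2(\omega\times(1,1,1))$ of $\alpha$ is therefore not identically zero. At a resonance, $k$ is parallel to $\omega\times(1,1,1)$. By \S\ref{three} we can thus fix $\Lambda^*\in\mathcal A$ with an open simple resonance $k\in\cK$ such that
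\[
B_2(k)\ne0,\qquad \partial_\Lambda(k\cdot\omega)\ne0 .
\]

\begin{lemma}\label{large}
For every $L$ there is a segment of a secular orbit, with $\Lambda\in\mathcal A$, $|z|<\epsilon$ and all $\zeta_j\ne0$, whose index in the given chart exceeds $L$ in absolute value.
\end{lemma}

\begin{proof}
Take $N$ large in terms of $|k|$. For $\Lambda$ near $\Lambda^*$, normalize to
\[
H=H_N(\Lambda,I,\psi)+O(|\zeta|^N),\qquad \psi=k\cdot\arg\zeta .
\]
Complete $\psi$ to a system of angles by a unimodular change, and let $J$ be its conjugate action, so that $\partial_J=k\cdot\partial_I$. The other two angles are cyclic for $H_N$.

Fix $I=\varrho^2(1,1,1)$, with $\varrho$ small. By \eqref{resnf}, where now $c_-=\overline{c_+}\ne0$,
\[
\partial_JH_N=k\cdot\omega(\Lambda)+O(\varrho^2),\qquad
\partial_\psi H_N=-2|c_+|\varrho^{|k|}\big(\sin(\psi+\arg c_+)+O(\varrho^2)\big).
\]
By the implicit function theorem, both vanish at some $\Lambda=\Lambda^*+O(\varrho^2)$ and some $\psi$ close to either zero of the sine. There
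\[
\partial_J^2H_N=2B_2(k)+o(1),\quad \partial^2_\psi H_N=\mp2|c_+|\varrho^{|k|}(1+o(1)),\quad \partial_J\partial_\psi H_N=O(\varrho^{|k|-2}).
\]
Since $|k|\ge6$, one of the two choices is a centre of the reduced system, with frequency of order $\varrho^{|k|/2}$. Follow the corresponding orbit for $L'$ periods of the small oscillations. By Lemma \ref{index}(ii), its index is $\pm2L'+O(1)$.

The variational equations of $H_N$ along this orbit have bounded constant coefficients and imaginary spectrum. During this time the linearized flow and its inverse are therefore $O(\varrho^{-3|k|})$, with an exponent independent of $N$. By variation of constants, for $N$ large and $\varrho$ small, the remainder changes the orbit and its linearized flow by $O(\varrho^{N/2})$. So it changes the index by $O(1)$.

Finally, the $|\Omega_j|$ are distinct and non-zero. Hence, up to numbering, the given chart differs from the present variables by rotations of the $\zeta_j$ and by terms $O(|\zeta|^2)$. Along the orbit all the $|\zeta_j|$ are close to $\varrho$, so this changes $\mathcal V=\bigoplus_j\R\zeta_j$ by $O(\varrho)$. It remains to take $L'$ large.
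\end{proof}

\subsection{Step 3: Averaging over the mean longitudes}

Let $T$ be the duration of the segment in Lemma \ref{large}. Let $\mathcal O'$ be a neighbourhood of its initial point $(\Lambda,\zeta)$, so small that all secular segments of duration $T$ starting in $\mathcal O'$ have index at least $L-O(1)$ in absolute value. Put $\mathcal O=\mathcal O'\times\T^2$.

Outside a subset of $\mathcal O$ of measure $O(\mu^{1/10}\log^4\mu)$, the initial actions $\Lambda^0$ satisfy
\begin{equation}\label{nonres}
|l\cdot\partial h_{\rm Kep}(\Lambda^0)|\ge\mu^{1/10}\qquad\text{for } 0<|l|\le\log^2\mu .
\end{equation}
The same holds, with half the bound, on the complex ball $|\Lambda-\Lambda^0|<\mu^{1/8}$. We apply there the normal form lemma of \cite{Poe}, in its version with secular variables \cite{BCV}. On a smaller domain of comparable size it gives a symplectic map, $O(\mu^{1/2})$-close to the identity in $C^1$, which transforms \eqref{full} into
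\[
h_{\rm Kep}(\Lambda)+\mu\tilde f(\Lambda,\zeta)+O(e^{-c\log^2\mu}),\qquad \tilde f=\av+O(\mu^{1/2}).
\]
The estimates hold on complex domains, uniformly in $\Lambda^0$.

Drop the remainder for the moment. Then the mean longitudes are cyclic, and the reduced flow over the time $T/\mu$ is $C^1$-close to the secular flow over the time $T$. By Lemma \ref{index}(ii), the index is at least $L-O(1)$ in absolute value.

The linearized flow and its inverse are $O(1/\mu)$ during this time, while the remainder is smaller than any power of $\mu$. Restoring it therefore changes the index by $O(1)$. So does the return to the original chart, which moves $\mathcal V$ by $O(\mu^{1/2})$.

Choose $L$ larger than the sum of all these dimensional constants. By Lemma \ref{index}(i), for small $\mu$ no primary torus passes through a point of $\mathcal O$ that satisfies \eqref{nonres}. \qed

\appendix
\section{Proof of Theorem \ref{criterion}}\label{appA}

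Suppose that $B$ converges on a set of positive measure. Choose a density point of this set at which no divisor vanishes, $\rho'\ne0$ and $\det\partial^2B_2\ne0$. Let $\rho_*$ be the value of $\rho$ there, and take $\sigma=\rho-\rho_*$ as the parameter. Since $\partial^2B_2$ is invertible, we can choose $v\in\R^3$, with $1/v_1,1/v_2,1/v_3$ rationally independent, such that
\begin{equation}\label{twist}
\frac d{ds}\,\rho\big(\omega+s\nabla B_2(v)\big)=1\qquad\text{at }\sigma=s=0 .
\end{equation}
The functions $b_N(\sigma)=B_N(v)$ are meromorphic near a small complex disc $|\sigma|\le r$. We establish three properties of them.

\begin{lemma}\label{poles}
If $H_{\sigma_0}$ has an open simple resonance $k$, then $b_{|k|-1}$ has a pole at $\sigma_0$.
\end{lemma}

\begin{proof}
Near $\sigma_0$, normalize $H|_\cN$ up to degree $2|k|-2$, keeping the harmonics in $\Z k$. This is holomorphic in $\sigma$. Then remove those harmonics for $\sigma\ne\sigma_0$. A new term depending only on $I$ requires at least two of them. So the only such term of degree at most $2|k|-2$ comes from the Poisson bracket of the two monomials in \eqref{resnf}. It equals
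\[
-\frac{c_+c_-}{k\cdot\omega}\;(k\cdot\partial_I)\prod_jI_j^{|k_j|}.
\]
At $I=v$ this has a pole, because $\sum k_j|k_j|/v_j\ne0$.
\end{proof}

\begin{lemma}\label{bound}
For $r$ small there are non-empty subsets $P_N$ of the disc, with at most $CN^2$ points, such that
\[
|b_N(\sigma)|\le\big(CN^2/d_N(\sigma)\big)^N,\qquad d_N(\sigma)=\operatorname{dist}(\sigma,P_N).
\]
\end{lemma}

\begin{proof}
After division by $\Omega_2-\Omega_3$, each divisor has the form
\[
D(\sigma)=l_1(\rho_*+\sigma)+l_2-\tau_j(\sigma),\qquad \tau_j=\frac{\Omega_j-\Omega_3}{\Omega_2-\Omega_3},\quad j\ge3 .
\]
If $|l_1|$ exceeds a fixed constant, then $|D(\sigma)-D(\sigma')|\ge|\sigma-\sigma'|$. Hence $|D(\sigma)|\ge\frac12|\sigma-p|$, where $p$ minimizes $|D|$ on the disc. The remaining divisors are bounded away from zero if $r$ is small. Let $P_N$ consist of $0$ and the points $p$ with $|l|\le2N$. Then all divisors with $|l|\le2N$ are at least $\Delta=c\,d_N(\sigma)$ in modulus.

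Use the sum of the moduli of the Taylor coefficients, weighted by $R^{\rm degree}$, as a norm. The non-quadratic part of $H$ has norm $O(R^4)$. Let $Y$ collect its monomials of degree at most $2N$ that have degree at most one in $(w,\bar w)$ and are not functions of $I$. Remove $Y$ by the flow of a Hamiltonian of norm at most $\|Y\|/\Delta$, losing $R/2N$ in the radius. The new terms have higher order than $Y$, and norm at most $C(N/R)^2R^4\|Y\|/\Delta$. This is at most $\|Y\|/2$ if $R^2=c'\Delta/N^2$.

After at most $N$ such steps $Y=0$, and the norm at radius $R/2$ is still $O(R^4)$. Therefore $|b_N|\le(C/R^2)^N$.
\end{proof}

\begin{lemma}\label{wedge}
For $r$ small there is a bounded holomorphic function $F$ on the convex domain
\[
\mathcal W=\big\{(\sigma,s):\ |\sigma|<r,\ |s|<r,\ \im(\sigma+s)>\tfrac1{10}(|\im\sigma|+|s|)\big\}
\]
such that, for $\im\sigma>0$, the Taylor series of $F(\sigma,\cdot)$ at $s=0$ is $\sum_{N\ge1}b_N(\sigma)s^N$.
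\end{lemma}

\begin{proof}
We construct a complex invariant torus with actions $sv$, and let $F$ be its energy.

\emph{The equations.} After one normalization step,
\[
H=\sum\Omega_j|z_j|^2+B_2(I)+O(|w|^2|z|^2)+O(|z|^6).
\]
For $U=(z,\bar z)/\sqrt s$ the equations read $\dot U=AU+sX(U;s)$, with $A$ diagonal and $X$ holomorphic in $(U,s,\sigma)$.

We look for $U(\theta)$, $\theta\in\T^3$, with absolutely summable Fourier coefficients, and we use the $\ell^1$ norm. We allow only harmonics $l$ with $\sum l_j=1$ in the $z$-components, and with $\sum l_j=-1$ in the $\bar z$-components. For $u$ near $(\sqrt{v_j})_{j\le3}$, let $U_u$ be given by
\[
\zeta_j=u_je^{\I\theta_j},\qquad \bar\zeta_j=u_je^{-\I\theta_j},\qquad w=\bar w=0 .
\]
Let $\pi$ be the projection that deletes these six Fourier coefficients. Put
\[
\omega^0=\omega+s\nabla B_2(u_1^2,u_2^2,u_3^2),\qquad L=\omega^0\cdot\partial_\theta-A,
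\]
so that $LU_u=sX(U_u;0)$. The torus $U=U_u+V$, with $V=\pi V$, is invariant with frequency $\omega^0+s\varpi$ if
\begin{equation}\label{inv}
LV+s(\varpi\cdot\partial_\theta)(U_u+V)=sY(V),\qquad Y(V)=X(U_u+V;s)-X(U_u;0).
\end{equation}
The coefficient of $e^{\I\theta_j}$ in the $\zeta_j$-component determines $\varpi_j=\varpi_j(V)=O(\|V\|+|s|)$. The projection of \eqref{inv} by $\pi$ becomes
\begin{equation}\label{fix}
V=sL^{-1}\big[\pi Y(V)-(\varpi(V)\cdot\partial_\theta)V\big].
\end{equation}

\emph{Solution.} The eigenvalues of $L$ on the range of $\pi$ are $\pm\I(l\cdot\omega^0-\Omega_j)$, with $\sum l_i=1$ and $1\le j\le d$, the six deleted modes excepted. We have
\[
l\cdot\omega^0-\Omega_j=(\omega^0_2-\omega^0_3)\big(l_1\rho(\omega^0)+l_2-\tau_j(\sigma)+O(s)\big),
\]
uniformly in $l$. By \eqref{twist}, if $r$ and the range of $u$ are small, then on $\mathcal W$
\[
\im\rho(\omega^0)\ge\tfrac1{20}(|\im\sigma|+|s|),\qquad |\im\tau_j|\le C|\im\sigma| .
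\]
Use the imaginary part when $|l_1|$ is comparable to $|l|$, and the real part otherwise. For all large $|l|$, this bounds the eigenvalues from below by $c(|\im\sigma|+|s|)|l|$. Any given finite set of eigenvalues is bounded away from zero once $r$ is small.

Consequently $\|sL^{-1}\partial_\theta\|\le C$, and $\|sL^{-1}\|$ tends to zero with $r$. So the right side of \eqref{fix} is a contraction on a small fixed ball. Its fixed point is holomorphic in $(\sigma,s,u)$, and $V,\varpi=O(s)$. Writing \eqref{fix} as $(1+sL^{-1}\varpi\cdot\partial_\theta)V=sL^{-1}\pi Y$, we also get $\|\partial_\theta V\|=O(s)$.

The error in \eqref{inv} now consists only of terms $e_je^{-\I\theta_j}$ in the $\bar\zeta_j$-components. Its symplectic product with $\partial_{\theta_j}U$ has zero mean, because the symplectic form is exact and the vector field is Hamiltonian. This gives $u_je_j=0$, so \eqref{inv} holds.

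The actions of $U=(Z,\bar Z)$ are $\langle-\I\bar Z\cdot\partial_{\theta_j}Z\rangle=u_j^2+O(s^2)$. Choose $u(\sigma,s)$, by the implicit function theorem, so that they equal $v$. Set $F=\langle H(\sqrt s\,U)\rangle$. This is bounded and holomorphic on $\mathcal W$, since $H$ is even.

\emph{Identification.} Let $\im\sigma>0$. Then no divisor vanishes, and $F(\sigma,\cdot)$ is holomorphic at $s=0$. The formal normalizing transformation, applied to the torus $\{I=sv,\ w=\bar w=0\}$, yields after rescaling a formal invariant torus with actions $v$ and energy $B(sv)$. After a formal translation of $\theta$ it has the form $U_u+V$, with $V=\pi V=O(s)$. Equation \eqref{fix} and the condition on the actions determine the Taylor coefficients of $V$ and $u$ in $s$ recursively. So this formal torus is the expansion of the one we constructed.
\end{proof}

By Lemmas \ref{bound} and \ref{wedge}, Proposition \ref{quasi} below applies. It gives an interval on which no $b_N$ has a pole. This contradicts assumption (ii) and Lemma \ref{poles}, and proves Theorem \ref{criterion}. \qed

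\section{A quasi-analyticity argument}\label{appB}

\begin{proposition}\label{quasi}
Let $b_N$ and $F$ be as in Lemmas \ref{bound} and \ref{wedge}. Suppose that $G_\sigma(s)=\sum b_N(\sigma)s^N$ has positive radius of convergence for a set of $\sigma\in(-r,r)$ of positive measure. Then all the $b_N$ are holomorphic in a common neighbourhood of some point of $(-r,r)$.
\end{proposition}

\begin{proof}
For harmonic measure, regular points and the two-constants theorem we refer to \cite{Ra}. Choose $M\ge1$ and a compact set $E\subset(-r,r)$ of positive measure on which $|b_N|\le M^N$ for all $N$. Almost every $\sigma_0\in E$ is a density point of $E$ and, by the Borel--Cantelli lemma, satisfies $d_N(\sigma_0)\ge cN^{-4}$ for all $N$. In Steps 1--4 we fix such a point and prove that $F(\sigma_0,\cdot)=G_{\sigma_0}$.

\smallskip\noindent{\bf Step 1.} \emph{For every $\varepsilon>0$ and all small $y>0$,}
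\begin{equation}\label{step1}
|b_N(\sigma_0+\I y)|\le y^{-\varepsilon N}\qquad(1\le N\le y^{-4}).
\end{equation}
Let $\mathfrak h$ be harmonic measure for the upper half-disc, seen from $\sigma_0+\I y$. Its density is $O(1/y)$, and $\mathfrak h(E^c)\to0$ as $y\to0$. The function $b_N$ is holomorphic in the half-disc and meromorphic near its closure. So $\log|b_N|$ is at most the Poisson integral of its boundary values. By Lemma \ref{bound},
\[
\frac1N\log|b_N(\sigma_0+\I y)|\le\log M+\mathfrak h(E^c)\log\frac{CN^2}{y^{10}}+\int\log^+\frac{y^{10}}{d_N}\,d\mathfrak h .
\]
The integral is $O(N^2y^{9})=O(y)$. Hence the right side is $o(\log\frac1y)$, which proves \eqref{step1}.

\smallskip\noindent{\bf Step 2: a comparison.}
For small $t>0$, the domain $\mathcal W$ contains $\Delta_t\times\{|s-\I t|\le t/2\}$, where $\Delta_t=\{|\sigma-\sigma_0|\le t/10\}$. So the Taylor coefficients $\phi_j(\sigma,t)=\partial_s^jF(\sigma,\I t)/j!$ satisfy
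\begin{equation}\label{cauchy}
|\phi_j(\sigma,t)|\le C(4/t)^j\qquad\text{on }\Delta_t .
\end{equation}
Fix $\varepsilon=1/240$ and consider the slit $\Gamma_t=\sigma_0+\I[\eta t,t/10]$. We take $\eta>0$ so small that its harmonic measure in $\Delta_t\setminus\Gamma_t$, seen from $\sigma_0$, is at least $1-\varepsilon$. This choice does not depend on $t$.

Let $S_K=\sum_{N\le K}b_N(\sigma)s^N$. For $\sigma\in\Gamma_t$, the function $F(\sigma,\cdot)$ is defined on the convex hull of the discs $|s|\le\eta t/2$ and $|s-\I t|\le t/2$, and $F-S_K$ vanishes at $0$ to order greater than $K$. Map this hull conformally onto a disc and apply the Schwarz lemma. We find that, if $\sigma\in\Gamma_t$ and $|S_K|\le1$ for $|s|\le2t$, then
\begin{equation}\label{schwarz}
|F-S_K|\le Ce^{-cK}\qquad\text{for }|s-\I t|\le t/4 .
\end{equation}

\smallskip\noindent{\bf Step 3: two estimates at $\sigma_0$.}
First take $K=t^{-1/20}$. For $N\le K$ we have $d_N\ge cN^{-4}/2$ on $\Delta_t$, and hence $|b_N|\le(CN^6)^N\le t^{-N/2}$. So $S_K$ is holomorphic and bounded by $1$ on $\Delta_t\times\{|s|\le2t\}$. The two-constants theorem carries \eqref{schwarz} from $\Gamma_t$ to $\sigma_0$. The tail of $G_{\sigma_0}$ is $O((2Mt)^K)$. So $u=F(\sigma_0,\cdot)-G_{\sigma_0}$ satisfies
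\begin{equation}\label{flat}
|u(s)|\le C\exp(-ct^{-1/20})\qquad\text{for }|s-\I t|\le t/4 .
\end{equation}

Next take $K=t^{-4}$. By Step 1, applied with $\varepsilon/2$, we have $|b_N|\le t^{-\varepsilon N}$ on $\Gamma_t$ for $N\le K$. So, on $\Gamma_t$, $|S_K|\le1$ for $|s|\le t^\varepsilon/2$, and the $j$-th Taylor coefficient of $S_K$ at $\I t$ is at most $(4t^{-\varepsilon})^j$. By \eqref{schwarz}, that of $F-S_K$ is at most $C(4/t)^j\exp(-ct^{-4})$, which is at most $1$ for $j\le t^{-3}$. The two-constants theorem and \eqref{cauchy} now give
\begin{equation}\label{middle}
|\phi_j(\sigma_0,t)|\le C4^jt^{-2\varepsilon j}=C4^jt^{-j/120}\qquad(j\le t^{-3}).
\end{equation}

\smallskip\noindent{\bf Step 4: $u$ vanishes.}
For all $j\ge1$ and all $t$ below a fixed threshold,
\[
|u^{(j)}(\I t)|/j!\le C^{j+1}j^{j/3}.
\]
For $j\le t^{-1/40}$ this follows from \eqref{flat}. For $t^{-1/40}\le j\le t^{-3}$ it follows from \eqref{middle}, and for $j\ge t^{-3}$ from \eqref{cauchy}. In the last two ranges $G_{\sigma_0}$ contributes at most $(4M)^j$.

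By \eqref{flat}, every derivative of $u$ tends to $0$ along the ray $s=\I t$. Taylor's formula gives $|u(\I t)|\le C^{j+1}j^{j/3}t^j$ for all $j$, and so $|u(\I t)|\le C\exp(-ct^{-3})$. But near $0$ the function $u$ is bounded and holomorphic in a sector about this ray, of opening $\pi/2>\pi/3$. By the Phragm\'en--Lindel\"of principle, $u\equiv0$.

\smallskip\noindent{\bf Step 5: extension across the real axis.}
We finish as in Hartogs' theorem on separate analyticity. Let $E'\subset E$ be a compact set of positive measure, consisting of points $\sigma_0$ as above. Let $\sigma_1$ be a density point of $E'$. Fix a small $t<1/(8M)$, and let $\Delta_t$ now be centred at $\sigma_1$.

On $\Delta_t$ we have \eqref{cauchy}. On $E'\cap\Delta_t$ we have $|\phi_j|\le(4M)^j$, because $F(\sigma,\cdot)=G_\sigma$ there. A density point is regular for the Dirichlet problem, so the harmonic measure of $E'$ in $\Delta_t\setminus E'$ tends to $1$ at $\sigma_1$. Hence there is a complex neighbourhood of $\sigma_1$ on which $|\phi_j|\le C(5M)^j$ for all $j$.

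For $\sigma$ in this neighbourhood, $\sum_j\phi_j(\sigma,t)(s-\I t)^j$ is holomorphic on the disc $|s-\I t|<1/(5M)$, which contains $s=0$. Since $\mathcal W$ is convex, this sum agrees with $F$ near $s=0$ when $\im\sigma>0$. Its Taylor coefficients at $s=0$ are therefore holomorphic extensions of the $b_N$.
\end{proof}

\end{document}
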